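\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,lmodern}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\begin{center}
\Large\textsc{Smooth limits of hypersurfaces and bigness of the cotangent bundle}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A smooth hypersurface of dimension $n\ge 2$ in projective space has no symmetric differentials. For $n=2$ and large degree it can nevertheless be deformed to a surface with big cotangent bundle, by resolving rational double points. We prove that such deformations exist in every dimension, for a set of degrees of density one, by a mechanism that uses no singularities. The deformation can be chosen so that its cotangent bundle is ample modulo a normal crossing divisor and all of its subvarieties have big cotangent bundle. The same holds for hypersurfaces in an arbitrary projective manifold.

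The examples are the iterated cyclic covers that Mori's degeneration attaches to a factorization of the degree. We show that $n$ large factors suffice, that a number of prime factors linear in $n$ suffices, and that in projective space fewer than $n$ factors never do.
\end{abstract}

\noindent\textbf{keywords:} symmetric differentials; big cotangent bundle; deformations of hypersurfaces; cyclic covers; polars.

\setcounter{section}{-1}
\section{Introduction}

By a theorem of Sakai \cite{Sak}, a smooth hypersurface of $\PP^{n+1}$, $n\ge2$, has no nonzero symmetric differential. Bogomolov and De Oliveira \cite{BDO} discovered that for surfaces this vanishing can be destroyed by deformation: the minimal resolution of a surface with enough rational double points has big cotangent bundle. Their method was refined in \cite{RR}, in \cite{BIX}, and by Asega, De Oliveira and Weiss \cite{ADOWI,ADOWII}. The last authors ask for which degrees the deformation class of a smooth surface in $\PP^3$ has a member with big cotangent bundle, and they reach degree $8$. Horikawa surfaces with big cotangent bundle were recently found in \cite{BDOR}; these too have singular canonical model.

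This approach is unavailable when $n\ge3$. A projective manifold deformation equivalent to a hypersurface of general type then has $b_2=1$, so it is its own canonical model. Jumps of $h^0(S^k\Omega^1)$ are known in every dimension for other families \cite{Bro}, but we know of no earlier example of even one symmetric differential on a deformation of a hypersurface of $\PP^{n+1}$, $n\ge3$. Our main result produces them in abundance.

Let $V$ be a complex projective manifold and $L$ a very ample line bundle. A \emph{smooth limit of hypersurfaces of degree $d$} is the central fiber $X_0$ of a smooth projective family over a disc whose other fibers are members of $|L^d|$. It is diffeomorphic to those fibers.

\begin{theorem}\label{thm:1}
Let $\dim V=n+1\ge3$.
\begin{itemize}
\item[(a)] If $d$ is a product of $n$ integers, each at least $4n^2$, then some smooth limit of hypersurfaces of degree $d$ has big cotangent bundle.

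\item[(b)] Suppose that $d$ is a product of $n$ integers, each at least $28n^{n+3}$, or that $d$ has at least $3500n$ prime factors, counted with multiplicity. Then there is a smooth limit $X_0$ of hypersurfaces of degree $d$ such that:
\begin{itemize}
\item[i)] $\Omega^1_{X_0}$ is ample modulo a simple normal crossing divisor;
\item[ii)] every resolution of every positive dimensional subvariety of $X_0$ has big cotangent bundle;
\item[iii)] $X_0$ is Kobayashi hyperbolic.
\end{itemize}
\end{itemize}
For each $n$, the degrees covered by (b) have natural density one.
\end{theorem}

In Section 1 we recall Mori's degeneration \cite{Mori}. Its central fibers are covers of the following kind. Let $B\subset\PP^r$ be a projective manifold of dimension $n\ge2$. For $i=1,\dots,c$ let $f_i$ be a form of degree $d_i=m_iw_i$, with $m_i\ge2$ and $w_i\ge1$. Suppose that the divisors $D_i=\{f_i=0\}\subset B$ are smooth and meet transversally. Set
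\begin{equation}\label{eq:cover}
Y=\{y_i^{m_i}=f_i,\ i=1,\dots,c\}\subset \operatorname{Tot}\Big(\bigoplus_i\OO_B(w_i)\Big).
\end{equation}
For $I\subset\{1,\dots,c\}$, let $R_I\subset Y$ be the locus where $y_i=0$ for all $i\in I$. Let $R_I^\circ\subset R_I$ be the open set where no other $y_i$ vanishes. In particular $R_\emptyset=Y$.

In Section 2 we prove positivity for these covers.

\begin{theorem}\label{thm:2}
\begin{itemize}
\item[(a)] If $c=n$ and
\begin{equation}\label{eq:criterion}
\sum_{i=1}^n\frac{w_i+1}{d_i-1}<\frac1{2n-1},
\end{equation}
then $\Omega^1_Y$ is big.

\item[(b)] Suppose that $r\le 2n+1$, $c=n$ and all $m_i\ge28n^{n+3}$. If the $f_i$ are general, then $\Omega^1_{R_I}$ is ample modulo $R_I\setminus R_I^\circ$ for every $I$ with $|I|<n$.

\item[(c)] The conclusion of (b) also holds if $c=350r$ and all $m_i\ge16$.
\end{itemize}
\end{theorem}

The closest earlier result is the almost ampleness of the logarithmic cotangent bundle along $n$ general divisors of large degree, due to Brotbek and Deng \cite{BDe}; see also \cite{DR} for orbifolds given by hyperplanes. Logarithmic positivity passes to a cover once the ramification orders are large with respect to the branch divisors. Mori's degeneration leaves no such freedom, since it forces $d_i=m_1\cdots m_i$. The point of Theorem \ref{thm:2} is that its bounds depend neither on the degrees $d_i$ nor on their ratios.

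We take from \cite{BDe} the idea of proving ampleness on a modification of the projectivized tangent bundle. We take from \cite{BDa,Xie} the idea of verifying ampleness for equations of Fermat type and then using openness. Our modification is described by polars. Giving each branch divisor a coefficient of size $1/d_i$ makes the estimates uniform, and in (c) the special equations are read off from an expander graph.

In Section 3 we deduce Theorem \ref{thm:1} and examine its hypothesis on $d$. Among the limits given by Mori's construction, the number $n$ of factors is optimal, and the number $3500n$ of primes is optimal up to the constant.

\begin{theorem}\label{thm:3}
A Mori limit of hypersurfaces of $\PP^{n+1}$ of length $c<n$ has no nonzero symmetric differential. This applies to every Mori limit when $d$ has fewer than $n$ prime factors.
\end{theorem}

Mori asked whether, for $n\ge3$, every smooth limit of hypersurfaces of prime degree is a hypersurface (see \cite{OS}). A positive answer would rule out Theorem \ref{thm:1} in prime degrees. We do not address that question. If the limit may have canonical singularities, however, no arithmetic condition is needed.

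\begin{theorem}\label{thm:4}
For all $n\ge2$ and $d\ge3n+1$, there is a hypersurface of degree $d$ in $\PP^{n+1}$ with canonical singularities whose resolutions have big cotangent bundle.
\end{theorem}

\section{Background}

\subsection{Positivity}

Let $Y$ be a projective manifold with an ample line bundle $\OO_Y(1)$. Write $\PP(T_Y)$ for the bundle of tangent lines. The bundle $\Omega^1_Y$ is \emph{big} if $\OO_{\PP(T_Y)}(1)$ is big. A \emph{negative differential} is a section of $S^k\Omega^1_Y\otimes\OO_Y(-j)$ with $k,j>0$. We say that $\Omega^1_Y$ is \emph{ample modulo} a closed subset $R$ if, for each nonzero tangent vector $v$ at a point outside $R$, there is a negative differential $\omega$ with $\omega(v)\neq0$.

We use four standard facts.
\begin{itemize}
\item[(F1)] If $A$ is a big line bundle and $H^0(Y,S^k\Omega^1_Y\otimes A^{-1})\ne0$ for some $k>0$, then $\Omega^1_Y$ is big. This follows from Kodaira's lemma and the relative ampleness of $\OO_{\PP(T_Y)}(1)$.
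\item[(F2)] Negative differentials vanish on entire curves \cite[Corollary 7.9]{Dem}.
\item[(F3)] For a proper morphism, flat or not, a line bundle that is ample on one fiber is ample on the fibers over a Zariski neighborhood \cite[Theorem 1.2.17]{Laz}.
\item[(F4)] If $A,A'$ are nef $\mathbb Q$-divisors on a projective variety of dimension $s$ and $A^s>sA^{s-1}A'$, then $A-A'$ is big \cite[Theorem 2.2.15]{Laz}.
\end{itemize}

The cover \eqref{eq:cover} is smooth. Indeed, the $f_i$ vanishing at a point of $B$ are part of a coordinate system, and on $Y$ they are replaced by the corresponding $y_i$. This also shows that $\{y_1\cdots y_c=0\}$ has simple normal crossings and that $R_I^\circ\to B$ is an immersion. The cover is connected because the inertia groups generate its Galois group. We denote by $\OO_Y(1)$ the pullback of $\OO_B(1)$, which is ample. Note also that
\begin{equation}\label{eq:ratio}
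\frac{w_i+1}{d_i-1}\le\frac2{m_i-1}.
\end{equation}

\subsection{Mori's degeneration}

Let $\dim V=n+1\ge3$, and let $B=\{f_0=0\}\in|L|$ be smooth. By generic projection, there are sections $x_0,\dots,x_r\in H^0(V,L)$ that embed $B$ in $\PP^r$ with $r\le2n+1$. A form of degree $e$ in the $x_j$ is then a section of $L^e$ on all of $V$. Given a factorization $d=m_1\cdots m_c$ with $m_i\ge2$, put
\begin{equation}\label{eq:tower}
w_1=1,\qquad w_i=m_1\cdots m_{i-1},\qquad d_i=m_1\cdots m_i.
\end{equation}
The following is the well known iteration of Mori's construction \cite{Mori}.

\begin{proposition}\label{prop:mori}
With the degrees \eqref{eq:tower}, the cover $Y$ of \eqref{eq:cover} is a smooth limit of hypersurfaces of degree $d$ in $V$.
\end{proposition}

\begin{proof}
Let $E$ be the total space of $\bigoplus_i L^{w_i}$. Define $\mathcal X\subset E\times\mathbb A^1$ by
\begin{equation}\label{eq:family}
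f_0=ty_1,\qquad y_i^{m_i}-f_i=ty_{i+1}\quad(i<c),\qquad y_c^{m_c}-f_c=0.
\end{equation}
These equations make sense because $d_i=w_{i+1}$. They show, successively, that $y_c,\dots,y_1$ are locally integral over $\OO_V[t]$. Hence $\mathcal X$ is finite over $V\times\mathbb A^1$, and so projective over $\mathbb A^1$.

The fiber over $0$ is $Y$. It is smooth, and its codimension in $E$ equals the number $c+1$ of equations. By the Jacobian criterion $\mathcal X\to\mathbb A^1$ is smooth along $Y$, and by properness it is smooth over a neighborhood of $0$.

For $t\ne0$, the first $c$ equations express each $y_i$ as a section of $L^{w_i}$ on $V$. The last equation then identifies the fiber with the zero scheme of a section of $L^d$.
\end{proof}

When $V=\PP^{n+1}$, $L=\OO(1)$ and $B=\PP^n$, one may replace $y_i^{m_i}-f_i$ in \eqref{eq:family} by any weighted homogeneous polynomial $G_i(x,y_1,\dots,y_i)$ of degree $d_i$ that is monic in $y_i$. Here $x_j$ has weight $1$ and $y_i$ has weight $w_i$. A smooth central fiber $\{G_1=\dots=G_c=0\}$ obtained in this way is called a \emph{Mori limit of length $c$}.

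\section{The polar variety and its positivity}

\subsection{From polars to symmetric differentials}

A point of $\PP(T_B)$ is a pair $(x,\ell)$, where $\ell\subset\PP^r$ is a line tangent to $B$ at $x$. Consider the $(\PP^1)^c$-bundle over $\PP(T_B)$
\[
Q=\{(x,\ell,p_1,\dots,p_c)\ :\ (x,\ell)\in\PP(T_B),\ p_i\in\ell\}.
\]
Let $h$ and $h_i$ be the hyperplane classes of $x$ and $p_i$, and let $\sigma$ be the Pl\"ucker class of $\ell$. These classes are nef, and their sum is ample.

Write $\partial_pf=\sum_jp_j\,\partial f/\partial x_j$. For any tuple $f=(f_1,\dots,f_c)$ of forms of degrees $d_i$, singular or not, the \emph{polar variety} is
\[
Z_f=\{\partial_{p_i}f_i(x)=0,\ i=1,\dots,c\}\subset Q,
\]
with its reduced structure. The \emph{weight} of a combination
\begin{equation}\label{eq:class}
\mathcal N=a_0\sigma+\sum_{i=1}^ca_ih_i-bh
\end{equation}
is the number $2a_0+\sum_{i\ge1} a_i(w_i+1)-b$.

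Now suppose that $f$ defines a cover $Y$ as in \eqref{eq:cover}. In a local trivialization of $\OO_Y(1)$, the $y_i$ and the entries of $x=(x_0,\dots,x_r)$ are functions. Consider the vector valued holomorphic $1$-forms
\[
q=x\wedge\dd x,\qquad \eta_i=w_iy_i\,\dd x-x\,\dd y_i.
\]
A change of trivialization by a unit $u$ multiplies $x,y_i,q,\eta_i$ by $u,u^{w_i},u^2,u^{w_i+1}$ respectively. Euler's formula and $d_i=m_iw_i$ give
\begin{equation}\label{eq:euler}
\partial_{\eta_i}f_i(x)=w_iy_i\,\dd(y_i^{m_i})-d_i\,y_i^{m_i}\,\dd y_i=0.
\end{equation}

Fix $I$ with $|I|<n$, and let $v\ne0$ be a tangent vector of $R_I^\circ$. Since $R_I^\circ\to B$ is an immersion, $x$ and $\dd x(v)$ are independent. They span a tangent line $\ell$ of $B$, with Pl\"ucker coordinates $q(v)$. Set
\[
p_i(v)=\eta_i(v)\quad(i\notin I),\qquad p_i(v)=x\quad(i\in I).
\]
These vectors are nonzero, because $y_i\neq0$ for $i\notin I$, and they represent points of $\ell$. They satisfy $\partial_{p_i}f_i(x)=0$. For $i\notin I$ this is \eqref{eq:euler}, and for $i\in I$ it holds because $f_i(x)=0$. We obtain a holomorphic map
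\[
\Phi_I:T_{R_I^\circ}\setminus\{\text{zero section}\}\longrightarrow Z_f.
\]

\begin{lemma}\label{lem:transfer}
Let $\mathcal N$ be as in \eqref{eq:class}, with integer coefficients, $a_0,\dots,a_c>0$, and negative weight. For each $P\in H^0(Z_f,\mathcal N)$ there is a negative differential $\omega$ on $R_I$ such that, on the domain of $\Phi_I$,
\[
\omega(v)\ne0\iff P(\Phi_I(v))\neq0.
\]
\end{lemma}

\begin{proof}
View $P$ as a function of nonzero vectors $(x,q,p_1,\dots,p_c)$ representing points of $Z_f$. It is homogeneous of degrees $(-b,a_0,a_1,\dots,a_c)$. Since $Z_f$ is compact,
\[
|P|\le \mathrm{const}\cdot|x|^{-b}|q|^{a_0}\prod_i|p_i|^{a_i}.
\]
Put $\omega(v)=P(x,q(v),p_1(v),\dots,p_c(v))$. The forms $q$ and $\eta_i$ are holomorphic everywhere, and $x$ never vanishes. So $\omega$ is locally bounded on the total space of $T_{R_I}$, and it extends holomorphically by Riemann's theorem.

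The extension is homogeneous in $v$ of degree $k=a_0+\sum_{i\notin I}a_i>0$, hence polynomial in $v$. A change of trivialization multiplies it by $u^{-j}$, where
\[
-j=2a_0+\sum_{i\notin I}a_i(w_i+1)+\sum_{i\in I}a_i-b.
\]
This is at most the weight of $\mathcal N$. Thus $\omega\in H^0(R_I,S^k\Omega^1_{R_I}\otimes\OO(-j))$ with $j>0$.
\end{proof}

\begin{proposition}\label{prop:nef}
Suppose that there are a tuple $f^0$ of forms of degrees $d_i$ and positive rational numbers $a_1,\dots,a_c,\kappa$ such that
\[
\sum_ia_ih_i-\kappa h\ \text{ is nef on }Z_{f^0},\qquad \sum_ia_i(w_i+1)<\kappa.
\]
Then, for general $f$ and every $I$ with $|I|<n$, the bundle $\Omega^1_{R_I}$ is ample modulo $R_I\setminus R_I^\circ$.
\end{proposition}

\begin{proof}
Add $\varepsilon(\sigma+h+\sum h_i)$ to the nef class, with $\varepsilon>0$ small and rational. The result is ample on $Z_{f^0}$ and still has negative weight. The $Z_f$ are the fibers of a projective family over the vector space of all tuples. By (F3), the class is ample on $Z_f$ for general $f$. By Bertini's theorem, a general $f$ also defines smooth transversal divisors $D_i$. For such $f$, some multiple $\mathcal N$ of the class is globally generated on $Z_f$. Apply Lemma \ref{lem:transfer} to its sections.
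\end{proof}

\subsection{The bigness criterion}

\begin{proof}[Proof (of Theorem \ref{thm:2}(a))]
The equation $\partial_{p}f_i(x)=0$ is linear in $p\in\ell$. It has exactly one solution, unless $x\in D_i$ and $\ell$ is tangent to $D_i$ at $x$. The pairs $(x,\ell)$ for which this exception occurs for all $i$ in a set $J$ form $\PP(T_{D_J})$, where $D_J=\bigcap_{i\in J}D_i$. This locus has codimension $2|J|$ or is empty. So the part of $Z_f$ on which the exceptional indices are exactly those of $J$ has dimension at most $2n-1-|J|$.

Every component of $Z_f$ has dimension at least $2n-1$. Hence $Z_f$ is irreducible and birational to $\PP(T_B)$, and $\Phi_\emptyset$ has dense image.

Put $\tau_i=h_i/(d_i-1)$ and $\tau_J=\prod_{i\in J}\tau_i$. Up to a positive factor, the class of $Z_f$ in $Q$ is
\[
\zeta=\prod_{i=1}^n(h+\tau_i)=\sum_Jh^{n-|J|}\tau_J.
\]
Since $h^{n+1}=0$, we have $h\zeta=\sum_{J\ne\emptyset}h^{n+1-|J|}\tau_J$. Each of these monomials occurs in the expansion of $(\sum_i\tau_i)\zeta$. Let $A=\sum_i\tau_i+\varepsilon(\sigma+h)$, which is ample for $\varepsilon>0$. Then $A\zeta-h\zeta$ is a nonnegative combination of products of nef classes, and therefore
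\[
A^{2n-1}\cdot Z_f\ \ge\ A^{2n-2}\cdot h\cdot Z_f.
\]
The left side is positive. By (F4), $A-\kappa h$ is big on $Z_f$ whenever $0<\kappa<1/(2n-1)$.

By \eqref{eq:criterion}, we can choose rational $\kappa$ and $\varepsilon$ so that this class has negative weight. Some multiple of it has a nonzero section. Lemma \ref{lem:transfer} turns that section into a nonzero negative differential on $Y$, and (F1) applies.
\end{proof}

\subsection{The case of $n$ branch divisors}

We choose each $f_i^0$ so that its polar equation bounds the degree of a pencil on any curve. Together, the $n$ pencils must control the point $x$.

\begin{lemma}\label{lem:pencils}
Let $z_0,\dots,z_n$ be the coordinates of $\PP^n$. There are forms $g_1,\dots,g_n$ of degree $n$ with the following property. Let $\gamma:C\to\PP^n$ be a morphism from a smooth projective curve. Define $\phi_i:C\to\PP^1$ by $\phi_i=g_i(\gamma)/z_i(\gamma)^n$, or by $\phi_i\equiv\infty$ if $z_i(\gamma)\equiv0$. Then
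\[
\deg\gamma^*\OO(1)\le n^{n-1}\sum_{i=1}^n\deg\phi_i.
\]
\end{lemma}

\begin{proof}
We claim that, for general $g_i$, any choice of one member from each pencil $\langle g_i,z_i^n\rangle$ has finite intersection.

Fix the set $J$ of indices for which the chosen member has the form $g_i-\beta_iz_i^n$. The other members cut out a linear space $\Lambda$ of dimension $|J|$. Call a tuple $(u_i)_{i\in J}$ of forms of degree $n$ bad if it has infinitely many common zeros on $\Lambda$. In a bad tuple, some $u_i$ vanishes on a positive dimensional component of the zero set in $\Lambda$ of the preceding forms. This imposes at least $n+1$ conditions on $u_i$, because $n+1$ distinct points impose independent conditions on forms of degree $n$. So the bad tuples have codimension at least $n+1$. Their translates by the tuples $(\beta_iz_i^n)_{i\in J}$, which depend on at most $n$ parameters, are therefore not dense. This proves the claim.

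Let $H$ be the hyperplane class of $\PP^n$. The equations $g_i=\phi_iz_i^n$ define $n$ divisors in $C\times\PP^n$, of classes $nH+\phi_i^*\OO(1)$. By the claim, their intersection is finite over $C$. It is thus an effective $1$-cycle $\Sigma$, and
\[
H\cdot\Sigma=n^{n-1}\sum_i\deg\phi_i.
\]
The graph of $\gamma$ is a component of $\Sigma$, and $H$ is nef. The inequality follows.
\end{proof}

\begin{lemma}\label{lem:lacunary}
Let $z$ and $g$ be forms on $\PP^r$ of degrees $1$ and $n$. Put $N=2r+1$. Let $e\geq1$ and $\delta\ge nNe+1$, and consider the form of degree $\delta$
\[
F=\sum_{\nu=0}^{N}x_{\lfloor\nu/2\rfloor}\;g^{\nu e}\,z^{\delta-1-n\nu e}.
\]
Let $x,p:C\to\PP^r$ be morphisms from a smooth projective curve, with $\partial_pF(x)\equiv0$ and $z(x)g(x)\not\equiv0$. Then $\phi=g(x)/z(x)^n$ satisfies
\[
e\deg\phi\le\deg p^*\OO(1)+(n+1)\deg x^*\OO(1).
\]
\end{lemma}

\begin{proof}
Represent $x$ and $p$ by nonzero vectors with entries in $\CC(C)$. Set
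\[
\alpha=(\delta-1)\frac{z(p)}{z(x)},\qquad
\beta=e\left(\frac{\partial_pg(x)}{g(x)}-n\frac{z(p)}{z(x)}\right).
\]
The equation $\partial_pF(x)=0$ becomes $\sum_\nu c_\nu\,(\phi^e)^\nu=0$, where
\[
c_\nu=z(x)g(x)\left(p_{\lfloor\nu/2\rfloor}+(\alpha+\nu\beta)\,x_{\lfloor\nu/2\rfloor}\right).
\]
Each $c_\nu$ is a polynomial of bidegree $(n+1,1)$ in $(x,p)$. It is therefore a section of $M=x^*\OO(n+1)\otimes p^*\OO(1)$.

Suppose that all the $c_\nu$ are zero. Subtracting $c_{2j}$ from $c_{2j+1}$ gives $\beta x_j=0$ for every $j$. So $\beta=0$ and $p=-\alpha x$. Applying $z$ gives $z(p)=-(\delta-1)z(p)$. Then $z(p)=0$, so $\alpha=0$ and $p=0$, a contradiction.

Hence $\sum_\nu c_\nu U^\nu$ defines an effective divisor of class $M\boxtimes\OO(N)$ on $C\times\PP^1$. This divisor contains the graph of $\phi^e$. Intersecting with the nef class $C\times\{\mathrm{pt}\}$ gives $\deg\phi^e\le\deg M$.
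\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:2}(b))]
Choose linear forms $z_0,\dots,z_n$ on $\PP^r$ with no common zero on $B$. Let $g_i(z_0,\dots,z_n)$ be given by Lemma \ref{lem:pencils}. Put $N=2r+1\le4n+3$ and $e_i=\lfloor(d_i-1)/(nN)\rfloor$. Then $e_i\ge1$, and so $d_i\le2nNe_i$. Let $f_i^0$ be the form of Lemma \ref{lem:lacunary} for $(z,g,e,\delta)=(z_i,g_i,e_i,d_i)$.

Let $C\to Z_{f^0}$ be a morphism from a smooth projective curve. Define $\phi_i$ as in Lemma \ref{lem:pencils}, for $\gamma=(z_0(x):\dots:z_n(x))$. Then
\[
e_i\deg\phi_i\le h_i\cdot C+(n+1)\,h\cdot C.
\]
This is trivial if $\phi_i$ is constant, and it is Lemma \ref{lem:lacunary} otherwise. Combining these inequalities with Lemma \ref{lem:pencils}, we find that
\[
\sum_i\frac{h_i}{e_i}-\kappa h\ \text{ is nef on }Z_{f^0},\qquad\text{where }\ \kappa=n^{1-n}-\sum_i\frac{n+1}{e_i}.
\]
For $n\ge2$ we have $(n+3)(4n+3)<14n^2$. Since $w_i+n+2\le(n+3)w_i$, it follows that
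\[
\sum_{i=1}^n\frac{w_i+n+2}{e_i}\le\sum_{i=1}^n\frac{2nN(n+3)}{m_i}<\frac{28n^4}{28n^{n+3}}=n^{1-n}.
\]
This says that $\sum_i(w_i+1)/e_i<\kappa$. Proposition \ref{prop:nef} applies with $a_i=1/e_i$.
\end{proof}

\subsection{The case of small ramification}

When the $m_i$ are bounded, the constant $\kappa$ of Proposition \ref{prop:nef} must be proportional to $c$. We achieve this with many linear pencils, arranged so that little degree is lost at their base points.

\begin{lemma}\label{lem:graph}
There is a $50$-regular multigraph without loops, with $14r$ vertices and $350r$ edges, in which every set $S$ of at most $r$ vertices spans at most $\frac{123}{14}|S|$ edges.
\end{lemma}

\begin{proof}
By Marcus, Spielman and Srivastava \cite{MSS}, for every $\Delta\ge3$ and every even number of vertices there is a $\Delta$-regular bipartite multigraph whose second largest adjacency eigenvalue is at most $2\sqrt{\Delta-1}$. Take $\Delta=50$ and $14r$ vertices. Write the indicator function of $S$ as a constant plus a vector orthogonal to the constants. Evaluating the adjacency form on it shows that twice the number of edges spanned by $S$ is at most
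\[
\frac{50|S|^2}{14r}+14|S|\le\frac{246}{14}|S|.\qedhere
\]
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:2}(c))]
Attach to each vertex $s$ of this graph a linear form $\lambda_s$ on $\PP^r$, so that any $r+1$ of the forms are independent. Then at most $r$ of them vanish at any point. If the $i$-th edge joins $s$ and $s'$, put $f^0_i=\lambda_s^{d_i}+\lambda_{s'}^{d_i}$. The corresponding equation of $Z_{f^0}$ is
\begin{equation}\label{eq:edge}
\lambda_s(x)^{d_i-1}\lambda_s(p_i)+\lambda_{s'}(x)^{d_i-1}\lambda_{s'}(p_i)=0.
\end{equation}
Let $C\to Z_{f^0}$ be a morphism from a smooth projective curve. We discard two kinds of edges.

1) Discard the vertices $s$ with $\lambda_s(x)\equiv0$, together with their edges. There are at most $r$ such vertices, so at most $50r$ edges are lost.

2) Discard the remaining edges for which $\lambda_s(p_i)\equiv\lambda_{s'}(p_i)\equiv0$. To count them, fix a general point of $C$. There each remaining $\lambda_s$ has exactly one zero on $\ell$. Group the remaining vertices according to this zero. Each group has at most $r$ elements, and each discarded edge has both ends in one group. By Lemma \ref{lem:graph}, at most $\frac{123}{14}\cdot14r=123r$ edges are lost.

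At least $177r$ edges survive. For each remaining vertex, let $E_s$ be the divisor of $\lambda_s(x)$ on $C$; it has degree $h\cdot C$. On a surviving edge, \eqref{eq:edge} gives
\[
\left(\frac{\lambda_s(x)}{\lambda_{s'}(x)}\right)^{d_i-1}=-\frac{\lambda_{s'}(p_i)}{\lambda_s(p_i)}.
\]
Comparing degrees, we obtain
\begin{equation}\label{eq:gcd}
\frac{h_i\cdot C}{d_i-1}\ \ge\ h\cdot C-\deg\min(E_s,E_{s'}).
\end{equation}

For $P\in C$ and $j\ge1$, let $S_{P,j}$ be the set of remaining vertices with $\operatorname{ord}_PE_s\ge j$. It has at most $r$ elements. An edge is spanned by $S_{P,j}$ for exactly $\deg\min(E_s,E_{s'})$ pairs $(P,j)$. Summing over the surviving edges and using Lemma \ref{lem:graph},
\[
\sum\deg\min(E_s,E_{s'})\le\frac{123}{14}\sum_{P,j}|S_{P,j}|=\frac{123}{14}\sum_s\deg E_s\le123r\,(h\cdot C).
\]
Now add the inequalities \eqref{eq:gcd}, and use $h_i\cdot C\ge0$ for the discarded edges. It follows that
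\[
\sum_i\frac{h_i}{d_i-1}-54r\,h\ \text{ is nef on }Z_{f^0}.
\]
By \eqref{eq:ratio}, $\sum_i(w_i+1)/(d_i-1)\le350r\cdot\frac2{15}<54r$. Proposition \ref{prop:nef} applies with $a_i=1/(d_i-1)$.
\end{proof}

\section{Applications}

\subsection{Deformations of hypersurfaces}

\begin{proof}[Proof (of Theorem \ref{thm:1})]
Take $B\subset\PP^r$ as in Section 1.2, and let $X_0$ be the cover \eqref{eq:cover} with the degrees \eqref{eq:tower} and general $f_i$. By Proposition \ref{prop:mori}, it is a smooth limit of hypersurfaces of degree $d$. It remains to choose the factorization.

In (a), use the given one. By \eqref{eq:ratio}, the left side of \eqref{eq:criterion} is at most $2n/(4n^2-1)<1/(2n-1)$. So Theorem \ref{thm:2}(a) applies.

In the first case of (b), apply Theorem \ref{thm:2}(b). In the second, $d$ has at least $3500n\ge1400(2n+1)\ge1400r$ prime factors. Group them into $350r$ factors $m_i$, each containing at least four primes. Then $m_i\ge16$, and Theorem \ref{thm:2}(c) applies. In both cases, $I=\emptyset$ gives i).

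Let $W\subset X_0$ be a subvariety of positive dimension, and let $I=\{i: y_i|_W=0\}$. Then $|I|<n$ and a general point of $W$ lies in $R_I^\circ$. Some negative differential on $R_I$ is therefore nonzero on a tangent vector of $W$ at a smooth point. The pullback of $\OO_{X_0}(1)$ to a resolution of $W$ is big, so (F1) gives ii).

The same argument applies to a nonconstant entire curve, with $I$ the set of $i$ for which $y_i$ vanishes on it. It yields a negative differential on $R_I$ that does not vanish on the curve, contrary to (F2). Brody's theorem then gives iii).

Finally, by the theorem of Hardy and Ramanujan, the integers with fewer than $3500n$ prime factors have density zero.
\end{proof}

\begin{example}
We have not optimized the constants, and \eqref{eq:criterion} gives smaller degrees than Theorem \ref{thm:1} states. For surfaces take $(m_1,m_2)=(15,6)$, and for threefolds take $(m_1,m_2,m_3)=(31,16,15)$. Since
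\[
\frac2{14}+\frac{16}{89}<\frac13,\qquad \frac2{30}+\frac{32}{495}+\frac{497}{7439}<\frac15,
\]
surfaces of degree $90$ in $\PP^3$ and threefolds of degree $7440$ in $\PP^4$ have smooth limits with big cotangent bundle.
\end{example}

\begin{remark}
\begin{itemize}
\item[i)] The surface of degree $90$ has ample canonical bundle and $c_1^2-c_2=-31500$. The criterion of \cite{ADOWI,ADOWII} compensates for a negative value of $c_1^2-c_2$ by the part of $h^1(S^k\Omega^1)$ localized at the singularities of the canonical model. Here that part is zero, and the non-localized part accounts for bigness on its own.

\item[ii)] The divisor $\{y_1\cdots y_c=0\}$ in Theorem \ref{thm:1}(b) cannot be made smaller. Along $\{y_i=0\}$, the direction $\partial/\partial y_i$ spans an ample line subbundle $\OO(w_i)$ of $T_{X_0}$. Every negative differential vanishes on it.
\end{itemize}
\end{remark}

\subsection{The number of factors}

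Theorem \ref{thm:3} is a weighted form of the vanishing theorems of Sakai \cite{Sak} and of Br\"uckmann and Rackwitz \cite{BR}.

\begin{proof}[Proof (of Theorem \ref{thm:3})]
Let $X_0=\{G_1=\dots=G_c=0\}$, and write $u=(x,y)\in\CC^{n+1+c}$. On the affine cone $\{G(u)=0\}$, the condition $x=0$ forces $y=0$. So the punctured cone is a $\CC^*$-bundle over $X_0$, and it is smooth of dimension $n+1$. Consider the scheme
\[
T=\{(u,\dot u)\ :\ G_i(u)=0,\ \dd G_i(u)\,\dot u=0,\ i=1,\dots,c\}\subset\CC^{2(n+1+c)}.
\]
Its open subset $T^\circ=\{u\ne0\}$ is the tangent bundle of the punctured cone, smooth of dimension $2n+2$. The complement has dimension at most $n+1+c\le2n$. Hence $T$ is a complete intersection that is regular in codimension one. It is therefore normal, and every regular function on $T^\circ$ is the restriction of a polynomial.

A section of $S^k\Omega^1_{X_0}$, $k>0$, defines such a function. It has degree $k$ in $\dot u$. It also has weight $0$, when each coordinate of $\dot u$ is given the weight of the corresponding coordinate of $u$. The ideal of $T$ is homogeneous for both gradings, so the polynomial can be chosen with this degree and weight. But a monomial of degree $k$ in $\dot u$ has weight at least $k$. So the section is zero.
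\end{proof}

\subsection{Singular limits in every degree}

For $n=2$, the differential used below is that of the tangent lines to a conic. It was used by Vojta \cite{Voj}, and its use on branched covers was developed in \cite{GFU}.

\begin{proof}[Proof (of Theorem \ref{thm:4})]
Identify $\PP^n$ with the space of binary forms $q$ of degree $n$. Choose distinct points $a_1,\dots,a_d\in\PP^1$ and put $l_j(q)=q(a_j)$. Any $n+1$ of these linear forms are independent, so $D=\{l_1\cdots l_d=0\}$ has simple normal crossings. Let
\[
X=\{y^d=l_1\cdots l_d\}\subset\PP^{n+1}.
\]
Its singularities have local equations $y^d=z_1\cdots z_s$. They are normal, toric and Gorenstein, hence canonical.

The resultant $\operatorname{Res}(q,\dot q)$ has bidegree $(n,n)$, and it is unchanged when a multiple of $q$ is added to $\dot q$. It therefore defines a nonzero section $\rho$ of $S^n\Omega^1_{\PP^n}\otimes\OO(2n)$.

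Write $\rho=\sum_\alpha\rho_\alpha\,\dd z^\alpha$ in affine coordinates in which the components of $D$ through a given point are $z_1=0,\dots,z_s=0$. If $z_j=\dd z_j=0$ for some $j\le s$, then $q$ and $\dot q$ have a common root, and $\rho$ vanishes. So $z_j$ divides $\rho_\alpha$ whenever $\alpha_j=0$. Consequently
\[
\frac{\rho}{l_1\cdots l_d}\in H^0\big(\PP^n,S^n\Omega^1_{\PP^n}(\log D)\otimes\OO(2n-d)\big).
\]

Pull this section back to a log resolution $\tilde X$ of $(X,\{y=0\})$. The pullback is logarithmic, so it has poles of order at most $n$ along each component of the preimage of $D$. The section $y$ vanishes on all these components. Multiplying by $y^n$ gives a nonzero section of $S^n\Omega^1_{\tilde X}\otimes\OO(3n-d)$. Since $d>3n$, (F1) shows that $\Omega^1_{\tilde X}$ is big. This property does not depend on the resolution.
\end{proof}

\begin{thebibliography}{AdOW23b}

\bibitem[AdOW23a]{ADOWI}
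Y.~D. Asega, B.~De Oliveira and M.~Weiss, \emph{Surface quotient singularities and bigness of the cotangent bundle: Part I}, 2023.

\bibitem[AdOW23b]{ADOWII}
Y.~D. Asega, B.~De Oliveira and M.~Weiss, \emph{Surface quotient singularities and bigness of the cotangent bundle: Part II}, arXiv:2312.03190.

\bibitem[BDO06]{BDO}
F.~Bogomolov and B.~De Oliveira, \emph{Hyperbolicity of nodal hypersurfaces}, J. Reine Angew. Math. \textbf{596} (2006), 89--101.

\bibitem[Bro16]{Bro}
D.~Brotbek, \emph{Symmetric differential forms on complete intersection varieties and applications}, Math. Ann. \textbf{366} (2016), 417--446.

\bibitem[BDa18]{BDa}
D.~Brotbek and L.~Darondeau, \emph{Complete intersection varieties with ample cotangent bundles}, Invent. Math. \textbf{212} (2018), 913--940.

\bibitem[BDe18]{BDe}
D.~Brotbek and Y.~Deng, \emph{On the positivity of the logarithmic cotangent bundle}, Ann. Inst. Fourier \textbf{68} (2018), 3001--3051.

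\bibitem[BDOR26]{BDOR}
D.~Brotbek, B.~De Oliveira and E.~Rousseau, \emph{Surfaces of general type with extremal cotangent dimension}, arXiv:2609.18798.

\bibitem[BR90]{BR}
P.~Br\"uckmann and H.-G. Rackwitz, \emph{$T$-symmetrical tensor forms on complete intersections}, Math. Ann. \textbf{288} (1990), 627--635.

\bibitem[BIX25]{BIX}
N.~Bruin, N.~Ilten and Z.~Xu, \emph{Local Euler characteristics of $A_n$-singularities and their application to hyperbolicity}, \'Epijournal G\'eom. Alg\'ebrique \textbf{9} (2025), Art.~2.

\bibitem[DR24]{DR}
L.~Darondeau and E.~Rousseau, \emph{Quasi-positive orbifold cotangent bundles: pushing further an example by Junjiro Noguchi}, \'Epijournal G\'eom. Alg\'ebrique \textbf{8} (2024).

\bibitem[Dem97]{Dem}
J.-P. Demailly, \emph{Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Proc. Sympos. Pure Math. \textbf{62}, Part 2 (1997), 285--360.

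\bibitem[GFU20]{GFU}
N.~Garcia-Fritz and G.~Urz\'ua, \emph{Families of explicit quasi-hyperbolic and hyperbolic surfaces}, Math. Z. \textbf{296} (2020).

\bibitem[Laz04]{Laz}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[MSS18]{MSS}
A.~Marcus, D.~Spielman and N.~Srivastava, \emph{Interlacing families IV: bipartite Ramanujan graphs of all sizes}, SIAM J. Comput. \textbf{47} (2018), 2488--2509.

\bibitem[Mor75]{Mori}
S.~Mori, \emph{On a generalization of complete intersections}, J. Math. Kyoto Univ. \textbf{15} (1975), 619--646.

\bibitem[OS20]{OS}
J.~C. Ottem and S.~Schreieder, \emph{On deformations of quintic and septic hypersurfaces}, J. Math. Pures Appl. \textbf{135} (2020), 140--158.

\bibitem[RR14]{RR}
X.~Roulleau and E.~Rousseau, \emph{Canonical surfaces with big cotangent bundle}, Duke Math. J. \textbf{163} (2014), 1337--1351.

\bibitem[Sak79]{Sak}
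F.~Sakai, \emph{Symmetric powers of the cotangent bundle and classification of algebraic varieties}, Lecture Notes in Math. \textbf{732}, Springer, 1979, 545--563.

\bibitem[Voj00]{Voj}
P.~Vojta, \emph{Diagonal quadratic forms and Hilbert's tenth problem}, Contemp. Math. \textbf{270} (2000), 261--274.

\bibitem[Xie18]{Xie}
S.-Y. Xie, \emph{On the ampleness of the cotangent bundles of complete intersections}, Invent. Math. \textbf{212} (2018), 941--996.

\end{thebibliography}

\end{document}
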